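\documentclass[11pt,a4paper]{article}
\usepackage[margin=25mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage[round,authoryear]{natbib}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\divergence}{div}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator*{\argmin}{arg\,min}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\bb}{\mathsf{b}}
\newcommand{\Tw}{T_{\mathrm w}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{Hydrodynamic Limit and Implicit Bias of Wide Networks\\ at the Edge of Stability}
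\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study wide two-layer networks trained by noisy gradient descent at a fixed learning rate $\eta$, large enough for the dynamics to reach the Edge of Stability.
As the width $N$ grows and the regularization $h$ vanishes, we prove that the law of the neurons solves a constrained Fokker--Planck equation. In this equation the tangent kernel is held below $2/\eta$ by a matrix Lagrange multiplier, which describes the covariance of the period-two oscillations.
The limit holds on every finite interval of slow time, with any number of eigenvalues at the threshold and with no assumption on the trajectory. It requires $h\log N\to0$, and we show that this condition is necessary.
We then determine the implicit bias. After a slow warm-up of the learning rate and of the labels, the limit converges exponentially fast, from any initialization with finite entropy and fourth moment, to the solution of a convex problem: it is the law closest to the prior among those that interpolate the data and are linearly stable.
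\end{abstract}

\section{Introduction}

Gradient descent (GD) on neural networks commonly runs at the \emph{edge of stability} (EoS). The leading Hessian eigenvalues rise to $2/\eta$ and stay there, while the iterates oscillate \citep{cohen2021}. The trained network then depends on the learning rate $\eta$, and one would like to know which network it is.

For small learning rates, mean-field theory answers this question. Noisy GD on a wide two-layer network follows a Fokker--Planck equation, which converges to the minimizer of a convex free energy \citep{mei2018}. That minimizer does not depend on $\eta$. \citet{chodron2026} adds the oscillations to this picture through a kinetic equation. His equation describes the regime below the threshold, and he leaves open the derivation of a hydrodynamic equation at the EoS.

We derive such an equation for noisy GD on a finite data set, and we use it to identify the trained network. The law of its neurons is
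\begin{equation}\label{eq:program}
 \rho_*=\argmin\Big\{\KL(\rho\,|\,\gamma)\ :\ \rho\text{ interpolates the data},\quad K(\rho)\preceq\tfrac2\eta\Id\Big\},
\end{equation}
where $\gamma$ is the Gaussian prior set by the weight decay and $K(\rho)$ is the tangent kernel. Predictions and kernel are both linear in $\rho$, so \eqref{eq:program} is a convex problem. The oscillations of GD produce its dual variable.

\paragraph{Edge of stability and implicit bias.}
Linear stability is a necessary condition on the minima that GD can select \citep{wu2018,mulayoff2021}. It does not say which stable minimum is reached, or whether one is reached. \citet{damian2023} explain the self-stabilization of one eigenvalue, under assumptions along a reference trajectory. Convergence at large step size is known near flat minima with a simple top eigenvalue \citep{macdonald2026}, and for logistic losses, where the dynamics eventually leaves the EoS \citep{cai2024}. To our knowledge, no earlier result identifies the limit of a nonlinear feature-learning network that remains at the EoS, on general data and from a general initialization.

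\paragraph{Continuous-time models.}
The Central flow \citep{cohen2025} models the averaged iterates by a gradient flow constrained to the stable region. \citet{berthier2026} obtains it formally, in a fixed dimension, as a limit in a sharp valley. The Rod flow \citep{regis2026}, the Edge flow \citep{marion2026} and the mean--fluctuation dynamics \citep{chodron2026} also resolve the transients. The last model is rigorously derived in a sharp valley, over a displacement that vanishes in the limit. Our equation is a Wasserstein analogue of the Central flow, with diffusion, and the neurons travel distances of order one.

\paragraph{Mean-field descriptions.}
The mean-field limits of \citet{mei2018} and \citet{chizat2018}, and the exponential convergence proved by \citet{nitanda2022} and \citet{chizat2022}, concern vanishing step sizes. The EoS is known to persist at large width in this scaling, from experiments and solvable models \citep{bordelon2023,noci2024}. Diffusions with constraints on their law are studied by \citet{eberle2017}, \citet{briand2020} and \citet{assadek2026}. There the constraint is part of the model. Here the stability constraint is absent from the algorithm and is created by the finite step size.

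\paragraph{Main contributions.}
We prove that the limit equation is globally well posed (Theorem~\ref{thm:wp}) and derive it from the discrete algorithm, together with the Hessian spectrum and the oscillation covariance (Theorem~\ref{thm:hydro}). We show that the condition relating width and regularization cannot be weakened (Proposition~\ref{prop:delay}). Finally, we prove global convergence to \eqref{eq:program} and compute the final sharpness (Theorem~\ref{thm:bias}). All assumptions concern the neuron, the data and the initialization. For a $\tanh$ network they hold for all data with distinct inputs and bounded labels, at every learning rate (Proposition~\ref{prop:example}).

\section{Hydrodynamic theory at the edge of stability}

\subsection{Setting and limit equation}

Let $\phi=(\phi_1,\dots,\phi_n):\R^d\to\R^n$ collect the outputs of one neuron on the $n$ training inputs, and let $y\in\R^n$ be the labels. For a law $\rho$ of neurons, the predictions and the tangent kernel are
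\[
 \Phi(\rho)=\int\phi\,\dd\rho,\qquad K(\rho)=\int\kappa\,\dd\rho,\qquad\text{where }\kappa=D\phi\,D\phi^T.
\]
We write $\lambda_1$ for the largest eigenvalue, $A:B=\tr(AB^T)$, $\gamma$ for the standard Gaussian law on $\R^d$, and $\KL(\rho)=\KL(\rho\,|\,\gamma)$.

The network has $N$ neurons, with empirical law $\rho^N_k$ at step $k$. It is trained by
\begin{equation}\label{eq:GD}
 \theta_i^{k+1}=(1-h)\,\theta_i^k-\eta_{kh}\,D\phi(\theta_i^k)^Tr_k+\sqrt{2h}\,\xi_i^k,
 \qquad r_k=\Phi(\rho_k^N)-y_{kh},
\end{equation}
where the $\xi_i^k$ are independent with law $\gamma$. This is GD on the loss $E=\frac12|\Phi(\rho^N)-y|^2$ with step $N\eta$, weight decay and Langevin noise, as in \citet{mei2018}. Any other fixed ratio of noise variance to weight decay reduces to this one by rescaling $\theta$. The learning rate $\eta$ does \emph{not} tend to zero. Only the regularization $h$ does, and $t=kh$ is the slow time.

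The subscripts on $\eta$ and $y$ describe a warm-up. Given an initial law $\rho_0$, set $y_0=\Phi(\rho_0)$ and choose any $\eta_0>0$ with $\eta_0K(\rho_0)\prec2\Id$. The pair $(y_t,1/\eta_t)$ moves at constant speed from $(y_0,1/\eta_0)$ to $(y,1/\eta)$ during $[0,\Tw]$, and is constant afterwards. If $\rho_0$ already interpolates, the labels do not move. If it is also strictly stable at rate $\eta$, one can take $\eta_0=\eta$ and there is no warm-up.

\paragraph{Assumptions.} The following are in force throughout.
\begin{enumerate}[label=(A\arabic*),leftmargin=*]
\item $\phi$ is real analytic and bounded, with bounded derivatives of every order. The functions $1,\phi_1,\dots,\phi_n$ are linearly independent.
\item Some law $\mu$ satisfies $\KL(\mu)<\infty$, $\Phi(\mu)=y$ and $\eta K(\mu)\prec2\Id$.
\item $\rho_0$ has a finite fourth moment and $\KL(\rho_0)<\infty$.
\end{enumerate}
Assumption (A2) says that \eqref{eq:program} is strictly feasible. The next condition is used only to identify the oscillation covariance, and is mentioned when needed.
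\begin{enumerate}[label=(A\arabic*),leftmargin=*,start=4]
\item The functions $1$, $\phi_a$ and $\kappa_{aa'}$ $(1\le a\le a'\le n)$ are linearly independent.
\end{enumerate}

\begin{proposition}[A standard example]\label{prop:example}
Let $\theta=(\mathsf a,\mathsf w)$ and $\phi_a(\theta)=\mathsf R\tanh(\mathsf a)\tanh(\mathsf w\cdot\hat x_a)$, where $\hat x_a=(x_a,1)$ and the inputs $x_a$ are distinct. If $\mathsf R>n\max_a|y_a|$, then \textnormal{(A1)} and \textnormal{(A2)} hold for every $\eta>0$. If moreover no three inputs are collinear, then \textnormal{(A4)} holds.
\end{proposition}

The proof is in Appendix~\ref{app:example}.

\paragraph{The limit equation.}
The unknowns are a law $\rho_t$, a vector $p_t\in\R^n$ and a symmetric $n\times n$ matrix $\Sigma_t$:
\begin{equation}\label{eq:PDE}
\begin{cases}
 \partial_t\rho_t=\Delta\rho_t+\divergence\big(\rho_t\,[\,\theta+\nabla(p_t\cdot\phi)+\nabla(\Sigma_t:\kappa)\,]\big),\\[4pt]
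 \Phi(\rho_t)=y_t,\qquad A_t:=2\Id-\eta_tK(\rho_t)\succeq0,\\[4pt]
 \Sigma_t\succeq0,\qquad\Sigma_t:A_t=0.
\end{cases}
\end{equation}
Put $\Psi=(\phi,\kappa)$ and $m=(p,\Sigma)$, so that $m\cdot\Psi=p\cdot\phi+\Sigma:\kappa$. By a solution we mean a locally bounded measurable $m_t$ together with the laws $\rho_t$ of
\begin{equation}\label{eq:SDE}
 \dd Z=-\big(Z+\nabla(m_t\cdot\Psi)(Z)\big)\dd t+\sqrt2\,\dd B,\qquad Z(0)\sim\rho_0,
\end{equation}
such that the second line of \eqref{eq:PDE} holds for all $t$ and the third for almost all $t$.

\begin{theorem}[Global well-posedness]\label{thm:wp}
There is $T_0<\infty$ such that, for every $\Tw\ge T_0$, equation \eqref{eq:PDE} has a solution on $[0,\infty)$ with $m_t$ and $\KL(\rho_t)$ bounded. The curve $(\rho_t)$ is unique.
\end{theorem}

\begin{proof}[Sketch of proof]
We penalize the constraints. Analyticity and (A2) make them nondegenerate on every sublevel set of the entropy, which bounds the multipliers. Bounded multipliers give a log-Sobolev inequality, which in turn bounds the entropy. The full proof is in Appendix~\ref{app:wp}.
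\end{proof}

From now on we fix $\Tw\ge T_0$ and this solution.

\subsection{Derivation from gradient descent}

\begin{theorem}[Hydrodynamic limit at the edge of stability]\label{thm:hydro}
Fix $T>0$, and let
\[
 N\to\infty,\qquad h\to0,\qquad h\log N\to0.
\]
Assume that the initial weights are independent of the noise and that $W_2(\rho_0^N,\rho_0)\to0$ in probability. The following limits hold in probability, uniformly in $t\in[0,T]$.
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*,itemsep=.5em]
\item \textnormal{\textbf{Law of the neurons.}} $W_2(\rho^N_{\lfloor t/h\rfloor},\rho_t)\to0$. If the initial weights are i.i.d.\ with law $\rho_0$, the neurons can be coupled with independent solutions $Z_i$ of \eqref{eq:SDE} so that
\[
 \max_{k\le T/h}\frac1N\sum_{i=1}^N|\theta_i^k-Z_i(kh)|^2
 =O_{\Prob}\Big(\big(h\log\tfrac Nh\big)^{1/4}+N^{-1/2}\Big).
\]
\item \textnormal{\textbf{Sharpness.}} At step $\lfloor t/h\rfloor$, the $n$ largest eigenvalues of $N\nabla^2E$ converge to those of $K(\rho_t)$, and the others converge to zero.
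\item \textnormal{\textbf{Oscillations.}} $\sum_{k<\lfloor t/h\rfloor}|r_{k+1}+r_k|^2\to0$. Under \textnormal{(A4)},
\[
 \sum_{k<\lfloor t/h\rfloor}\frac{\eta_{kh}^2}4\,r_kr_k^T\longrightarrow\int_0^t\Sigma_s\,\dd s.
\]
\end{enumerate}
\end{theorem}

In (ii), $E$ is the loss with the current labels $y_{kh}$. Part (iii) says that when $\Sigma_t\ne0$, the residual has average size $\sqrt h$ and flips sign at each step.

\begin{proof}[Sketch of proof]
We project the iterate onto the interpolation manifold and compare the projection with the processes $Z_i$. An oscillation $r$ moves the projection by $-\frac{\eta^2}4\nabla(rr^T:\kappa)$. The work of this force cancels against the growth of the oscillation, which gives an energy inequality for any number of modes (Lemma~\ref{lem:energy}). Two quantities remain to be controlled. The sum $\sum_k|r_k|^2$ is bounded by nondegeneracy of the constraints (Lemma~\ref{lem:total}). The excess of the sharpness over $2/\eta$ is small on average, because finite-width noise triggers the instability quickly (Lemma~\ref{lem:violation}). The full proof is in Appendix~\ref{app:hydro}.
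\end{proof}

The last mechanism cannot be dispensed with. In an exponentially wide network, the noise averages out too well to start the oscillations on time.

\begin{proposition}[The width condition is necessary]\label{prop:delay}
Take the neuron of Proposition~\ref{prop:example}, with $y=0$ and $\eta\lambda_1(K(\gamma))>2$. Draw the initial weights independently from a centered isotropic Gaussian $\rho_0$ with $\eta K(\rho_0)\prec2\Id$, and let $\eta_0=\eta$. If $h\to0$ and $\liminf h\log N>0$, then for some $t>0$ the law $\rho^N_{\lfloor t/h\rfloor}$ converges in probability to a law $\rho$ with $\eta\lambda_1(K(\rho))>2$. In particular, it does not converge to $\rho_t$.
\end{proposition}

This is an instance of delayed period doubling \citep{baesens1991}, and is proved in Appendix~\ref{app:delay}. It shows that \eqref{eq:PDE} cannot in general be obtained by sending $N\to\infty$ first.

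\subsection{Comparison to other models}

\paragraph{Mean-field Langevin dynamics.}
Where $A_t\succ0$, we have $\Sigma_t=0$. Equation \eqref{eq:PDE} is then the Langevin dynamics restricted to interpolating laws, and the learning rate plays no role.

\paragraph{Mean--fluctuation dynamics.}
The kinetic equation of \citet{chodron2026} gives each neuron its own fluctuation variable. At the EoS this variable is determined by the residual: neuron $i$ oscillates by $\frac\eta2D\phi(\theta_i)^Tr_k$. All the fluctuations are therefore described by the single matrix $\Sigma_t$. Inserting their covariance into the curvature drift of the mean--fluctuation model gives the force $\nabla(\Sigma_t:\kappa)$, up to a term that is absorbed in $p_t$.

\paragraph{Central flow.}
The last line of \eqref{eq:PDE} is the complementarity condition postulated by \citet{cohen2025}. In parameter space the stable region is not convex, so one cannot expect the constrained flow to find a global minimum. In the space of laws it is convex, which is what the next section uses.

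\section{Implicit bias of the learning rate}

Let $\rho_\circ$ be the minimizer of $\KL$ under the sole constraint $\Phi(\rho)=y$. It does not depend on $\eta$.

\begin{theorem}[Global convergence and implicit bias]\label{thm:bias}
\leavevmode
\begin{enumerate}[label=\textnormal{(\roman*)},leftmargin=*,itemsep=.5em]
\item \textnormal{\textbf{The selected law.}} Problem \eqref{eq:program} has a unique solution. It is
\[
 \rho_*\propto\exp\big(-p_*\cdot\phi-\Sigma_*:\kappa\big)\,\gamma,
 \qquad\Sigma_*\succeq0,\qquad\Sigma_*:\big(2\Id-\eta K(\rho_*)\big)=0.
\]
\item \textnormal{\textbf{Convergence.}} There are $C,\alpha>0$ such that, for $t\ge\Tw$,
\[
 \KL(\rho_t\,|\,\rho_*)+W_2(\rho_t,\rho_*)^2\le Ce^{-\alpha(t-\Tw)}.
\]
In the regime of Theorem~\ref{thm:hydro}, for each fixed $t\ge\Tw$,
\[
 W_2(\rho^N_{\lfloor t/h\rfloor},\rho_*)\le Ce^{-\alpha(t-\Tw)/2}+o_{\Prob}(1).
\]
\item \textnormal{\textbf{Final sharpness.}} We have
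\[
 \lambda_1(K(\rho_*))=\min\big\{2/\eta,\ \lambda_1(K(\rho_\circ))\big\}.
\]
If $\eta\lambda_1(K(\rho_\circ))\le2$, then $\rho_*=\rho_\circ$. Otherwise $\Sigma_*\ne0$.
\item \textnormal{\textbf{Persistent oscillations.}} Under \textnormal{(A4)}, $\int_t^{t+1}\Sigma_s\,\dd s\to\Sigma_*$ as $t\to\infty$.
\end{enumerate}
\end{theorem}

\begin{proof}[Sketch of proof]
Part (i) is convex duality. For (ii), the entropy dissipation is the Fisher information relative to a Gibbs law built from the current multipliers. By complementarity, the entropy relative to that law dominates the optimality gap. The full proof is in Appendix~\ref{app:bias}.
\end{proof}

Below the critical rate $2/\lambda_1(K(\rho_\circ))$, the learning rate has no effect on the limit. Above it, the network ends exactly at the EoS, and each neuron pays the penalty $\Sigma_*:\kappa(\theta)$ for its contribution to the critical directions. By (iv) and Theorem~\ref{thm:hydro}(iii), the time-averaged training loss then settles at $2h\tr(\Sigma_*)/\eta^2$ to leading order. In Proposition~\ref{prop:example}, this second case occurs for all large $\eta$.

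\section{Discussion}

For wide two-layer networks, noisy GD at the EoS solves a convex problem with a semidefinite constraint. The neurons carry the primal variable and the oscillations carry the dual one. Several questions remain open.

\paragraph{Training without warm-up.}
The warm-up keeps the residual small. We do not analyze a first phase with a large step and a residual of order one. Theorem~\ref{thm:hydro} allows arbitrary initial configurations, so it applies after any such phase that ends near a strictly stable interpolating law satisfying (A3).

\paragraph{Noise and unbounded neurons.}
Our results do not cover noiseless GD, and Proposition~\ref{prop:delay} suggests that its limit can be different. They also assume bounded smooth neurons, which excludes ReLU networks.

\paragraph{Quantitative bounds.}
The constants $T_0$ and $\alpha$ come from a compactness argument, and we do not control their dependence on $n$, $d$ and $\eta$. The particle estimate is not uniform in time, and its rate is probably not optimal.

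\begin{thebibliography}{99}\small
\bibitem[Ambrosio et al.(2008)]{ags} L.~Ambrosio, N.~Gigli and G.~Savar\'e. \emph{Gradient Flows in Metric Spaces and in the Space of Probability Measures}. Birkh\"auser, 2nd edition, 2008.
\bibitem[Arora et al.(2022)]{arora2022} S.~Arora, Z.~Li and A.~Panigrahi. Understanding gradient descent on the edge of stability in deep learning. \emph{ICML}, 2022.
\bibitem[Assadek(2026)]{assadek2026} M.~A.~A. Assadek. A constrained Wasserstein gradient flow for mean-field Langevin dynamics. arXiv:2610.06343, 2026.
\bibitem[Baesens(1991)]{baesens1991} C.~Baesens. Slow sweep through a period-doubling cascade: delayed bifurcations and renormalisation. \emph{Physica D}, 53, 1991.
\bibitem[Berthier(2026)]{berthier2026} R.~Berthier. The multiple timescales of gradient descent on the edge of stability: a perturbative derivation of the central flow. arXiv:2609.01034, 2026.
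\bibitem[Bogachev et al.(2015)]{bkrs} V.~Bogachev, N.~Krylov, M.~R\"ockner and S.~Shaposhnikov. \emph{Fokker--Planck--Kolmogorov Equations}. AMS, 2015.
\bibitem[Bordelon and Pehlevan(2023)]{bordelon2023} B.~Bordelon and C.~Pehlevan. Dynamics of finite width kernel and prediction fluctuations in mean field neural networks. arXiv:2304.03408, 2023.
\bibitem[Briand et al.(2020)]{briand2020} P.~Briand, P.~Cardaliaguet, P.-\'E. Chaudru de Raynal and Y.~Hu. Forward and backward stochastic differential equations with normal constraints in law. \emph{Stochastic Process. Appl.}, 130, 2020.
\bibitem[Cai et al.(2024)]{cai2024} Y.~Cai, J.~Wu, S.~Mei, M.~Lindsey and P.~Bartlett. Large stepsize gradient descent for non-homogeneous two-layer networks: margin improvement and fast optimization. \emph{NeurIPS}, 2024.
\bibitem[Chizat(2022)]{chizat2022} L.~Chizat. Mean-field Langevin dynamics: exponential convergence and annealing. arXiv:2202.01009, 2022.
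\bibitem[Chizat and Bach(2018)]{chizat2018} L.~Chizat and F.~Bach. On the global convergence of gradient descent for over-parameterized models using optimal transport. \emph{NeurIPS}, 2018.
\bibitem[Chodron de Courcel(2026)]{chodron2026} A.~Chodron de Courcel. Mean--fluctuation dynamics at the edge of stability. arXiv:2606.05326, 2026.
\bibitem[Cohen et al.(2021)]{cohen2021} J.~Cohen, S.~Kaur, Y.~Li, J.~Z. Kolter and A.~Talwalkar. Gradient descent on neural networks typically occurs at the edge of stability. \emph{ICLR}, 2021.
\bibitem[Cohen et al.(2025)]{cohen2025} J.~Cohen, A.~Damian, A.~Talwalkar, J.~Z. Kolter and J.~D. Lee. Understanding optimization in deep learning with central flows. \emph{ICLR}, 2025.
\bibitem[Csisz\'ar(1975)]{csiszar1975} I.~Csisz\'ar. $I$-divergence geometry of probability distributions and minimization problems. \emph{Ann. Probab.}, 3, 1975.
\bibitem[Damian et al.(2023)]{damian2023} A.~Damian, E.~Nichani and J.~D. Lee. Self-stabilization: the implicit bias of gradient descent at the edge of stability. \emph{ICLR}, 2023.
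\bibitem[Eberle et al.(2017)]{eberle2017} S.~Eberle, B.~Niethammer and A.~Schlichting. Gradient flow formulation and longtime behaviour of a constrained Fokker--Planck equation. \emph{Nonlinear Anal.}, 158, 2017.
\bibitem[Holley and Stroock(1987)]{holley1987} R.~Holley and D.~Stroock. Logarithmic Sobolev inequalities and stochastic Ising models. \emph{J. Stat. Phys.}, 46, 1987.
\bibitem[Jin et al.(2017)]{jin2017} C.~Jin, R.~Ge, P.~Netrapalli, S.~Kakade and M.~Jordan. How to escape saddle points efficiently. \emph{ICML}, 2017.
\bibitem[Katzenberger(1991)]{katzenberger1991} G.~Katzenberger. Solutions of a stochastic differential equation forced onto a manifold by a large drift. \emph{Ann. Probab.}, 19, 1991.
\bibitem[MacDonald and Vidal(2026)]{macdonald2026} L.~E. MacDonald and R.~Vidal. Dynamics of gradient descent with large step size near a manifold of flat minima. arXiv:2607.08380, 2026.
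\bibitem[Marion(2026)]{marion2026} P.~Marion. Edge Flow: a tractable and predictive continuous-time model for gradient descent at the edge of stability. arXiv:2606.18080, 2026.
\bibitem[Mei et al.(2018)]{mei2018} S.~Mei, A.~Montanari and P.-M. Nguyen. A mean field view of the landscape of two-layer neural networks. \emph{PNAS}, 115, 2018.
\bibitem[Mulayoff et al.(2021)]{mulayoff2021} R.~Mulayoff, T.~Michaeli and D.~Soudry. The implicit bias of minima stability: a view from function space. \emph{NeurIPS}, 2021.
\bibitem[Nitanda et al.(2022)]{nitanda2022} A.~Nitanda, D.~Wu and T.~Suzuki. Convex analysis of the mean field Langevin dynamics. \emph{AISTATS}, 2022.
\bibitem[Noci et al.(2024)]{noci2024} L.~Noci, A.~Meterez, T.~Hofmann and A.~Orvieto. Super consistency of neural network landscapes and learning rate transfer. arXiv:2402.17457, 2024.
\bibitem[Otto and Villani(2000)]{otto2000} F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.}, 173, 2000.
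\bibitem[Regis and Chewi(2026)]{regis2026} E.~Regis and S.~Chewi. Rod Flow: a continuous-time model for gradient descent at the edge of stability. arXiv:2602.01480, 2026.
\bibitem[Sznitman(1991)]{sznitman1991} A.-S. Sznitman. Topics in propagation of chaos. \emph{Lecture Notes in Math.} 1464, Springer, 1991.
\bibitem[Wu et al.(2018)]{wu2018} L.~Wu, C.~Ma and W.~E. How SGD selects the global minima in over-parameterized learning: a dynamical stability perspective. \emph{NeurIPS}, 2018.
\end{thebibliography}

\appendix

\section{Analysis of the limit equation}

\paragraph{Notation.}
Write $\rho(\psi)=\int\psi\,\dd\rho$ and $\mathcal L=\Delta-\theta\cdot\nabla$, and set
\[
 \cM=\{(p,\Sigma):\Sigma\succeq0\},\qquad
 \bb_t=\big(y_t,\tfrac2{\eta_t}\Id\big),\qquad
 \Gamma(\rho)=\rho(D\Psi\,D\Psi^T),\qquad
 \pi_m\propto e^{-m\cdot\Psi}\gamma.
\]
Thus $m\cdot\Gamma(\rho)m=\int|\nabla(m\cdot\Psi)|^2\dd\rho$. A law $\rho$ is \emph{feasible at time $t$} if $\Phi(\rho)=y_t$ and $\eta_tK(\rho)\preceq2\Id$. Equivalently,
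\begin{equation}\label{eq:feasible}
 m\cdot(\rho(\Psi)-\bb_t)\le0\qquad\text{for all }m\in\cM.
\end{equation}
The points $\bb_t$ fill a segment that does not depend on $\Tw$. For each $t$, the corresponding mixture $\mu_t$ of $\rho_0$ and $\mu$ is feasible, with $\eta_tK(\mu_t)\prec2\Id$ and
\[
 \KL(\mu_t)\le H_0:=\max\{\KL(\rho_0),\KL(\mu)\}.
\]
For any locally bounded $m_t$, It\^o's formula applied to \eqref{eq:SDE} gives
\begin{equation}\label{eq:moments}
 \frac{\dd}{\dd t}\rho_t(\Psi)=\rho_t(\mathcal L\Psi)-\Gamma(\rho_t)m_t.
\end{equation}

\paragraph{Standard results.} We use three known facts.
\begin{enumerate}[label=(S\arabic*),leftmargin=*]
\item Sublevel sets of $\KL$ are weakly compact and have bounded second moments.
\item Let $\rho_t=f_t\gamma$ be the laws of \eqref{eq:SDE}, with $m_t$ locally bounded and $\KL(\rho_0)<\infty$. Then $\KL(\rho_t)$ is locally absolutely continuous, with derivative $-\int\nabla\log f_t\cdot(\nabla\log f_t+\nabla(m_t\cdot\Psi))\,\dd\rho_t$. See \citet[Section~7.4]{bkrs} for the integrability of the Fisher information, and \citet[Chapter~10]{ags} for the chain rule.
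\item If $|m\cdot\Psi|\le c$ everywhere and $\alpha=2e^{-2c}$, then
\[
 I(\rho\,|\,\pi_m):=\int\Big|\nabla\log\frac{\dd\rho}{\dd\pi_m}\Big|^2\dd\rho\ge\alpha\KL(\rho\,|\,\pi_m),
 \qquad W_2(\rho,\pi_m)^2\le\frac4\alpha\KL(\rho\,|\,\pi_m)
\]
\citep{holley1987,otto2000}.
\end{enumerate}

\subsection{Nondegeneracy of the constraints}

\begin{lemma}[Nondegeneracy]\label{lem:nondeg}
If $m\in\cM$ and the function $m\cdot(\Psi-\bb_t)$ is a nonnegative constant, then $m=0$. Moreover, for every $H$ there is $C_H$ such that, for all $t$, all $m\in\cM$ and all $\rho$ with $\KL(\rho)\le H$,
\begin{equation}\label{eq:nondeg}
 |m|\le C_H\Big(\big(m\cdot\Gamma(\rho)m\big)^{1/2}+\big[m\cdot(\rho(\Psi)-\bb_t)\big]_-\Big),
\end{equation}
where $[\,\cdot\,]_-$ is the negative part. The constant does not depend on $\Tw$.
\end{lemma}

\begin{proof}
Integrating the constant against $\mu_t$ gives $\Sigma:(K(\mu_t)-\frac2{\eta_t}\Id)\ge0$. The second factor is negative definite, so $\Sigma=0$. Then $p\cdot\phi$ is constant, and $p=0$ by (A1).

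Both sides of \eqref{eq:nondeg} are homogeneous in $m$. The bracket is continuous in $(m,\rho,\bb_t)$, and for $|m|=1$ these variables range over a compact set, by (S1). It suffices to show that the bracket does not vanish there. If it did, the analytic function $|\nabla(m\cdot\Psi)|^2$ would vanish $\rho$-almost everywhere. Since $\rho$ has a density, it would vanish identically. Then $m\cdot(\Psi-\bb_t)$ would be constant, and nonnegative because the second term vanishes. This contradicts the first claim.
\end{proof}

\subsection{Proof of the well-posedness theorem}\label{app:wp}

\begin{proof}[Proof of Theorem~\ref{thm:wp}]
\underline{Penalization.}
Let $\Pi$ be the projection onto the cone $\cM$. It fixes the vector component and takes the positive part of the matrix component. For $L>0$, solve \eqref{eq:SDE} with
\[
 m_t=L\,\Pi x_t,\qquad x_t=\rho_t(\Psi)-\bb_t.
\]
This McKean--Vlasov equation has Lipschitz coefficients, hence a unique global solution \citep{sznitman1991}. We have $m_0=0$ and $m\cdot x=|m|^2/L$. The gradient of $\frac12|\Pi x|^2$ is $\Pi x$, so \eqref{eq:moments} gives
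\begin{equation}\label{eq:mult}
 \frac{\dd}{\dd t}\frac{|m|^2}{2L}=m\cdot\big(\rho(\mathcal L\Psi)-\dot\bb\big)-m\cdot\Gamma(\rho)m.
\end{equation}
Integration by parts gives $m\cdot\rho(\mathcal L\Psi)=-\int\nabla(m\cdot\Psi)\cdot\nabla\log f\,\dd\rho$. Adding (S2), we find that $F=\KL(\rho)+|m|^2/(2L)$ satisfies
\begin{equation}\label{eq:diss}
 \dot F=-I(\rho\,|\,\pi_m)-m\cdot\dot\bb.
\end{equation}

\underline{Bounds uniform in $L$.}
Take $\Tw$ large enough that $|\dot\bb|\le1$, and work up to the first time at which $F=H:=H_0+1$. By (S1), $|\rho(\mathcal L\Psi)|\le C$. Since $m\cdot x\ge0$, Lemma~\ref{lem:nondeg} bounds the right side of \eqref{eq:mult} by $(C+1)|m|-C_H^{-2}|m|^2$. Hence
\[
 |m|\le m_{\max}:=(C+1)C_H^2.
\]
So (S3) holds for $\pi_m$, with a constant $\alpha$ independent of $L$ and $\Tw$.

We now adapt the argument of \citet{nitanda2022} and \citet{chizat2022}. Let $\mu'$ be feasible at time $t$, with finite entropy. By \eqref{eq:feasible},
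\begin{align*}
 \KL(\rho\,|\,\pi_m)&\ge\KL(\rho\,|\,\pi_m)-\KL(\mu'\,|\,\pi_m)\\
 &=\KL(\rho)-\KL(\mu')+m\cdot x-m\cdot(\mu'(\Psi)-\bb_t)\ \ge\ F-\KL(\mu').
\end{align*}
With \eqref{eq:diss}, this gives
\begin{equation}\label{eq:gap}
 \dot F\le-\alpha\big(F-\KL(\mu')\big)+m_{\max}|\dot\bb|.
\end{equation}
Choose $T_0$ so that $\Tw\ge T_0$ also implies $m_{\max}|\dot\bb|\le\alpha/2$. Taking $\mu'=\mu_t$ and using $F_0\le H_0$, we get $F\le H_0+\frac12$. The level $H$ is never reached, so these bounds hold for all time. After the warm-up, \eqref{eq:gap} gives
\begin{equation}\label{eq:decay}
 \KL(\rho_t)\le\KL(\mu')+He^{-\alpha(t-\Tw)}\qquad(t\ge\Tw)
\end{equation}
for every $\mu'$ that is feasible for \eqref{eq:program}.

\underline{Passage to the limit.}
Restore the index $L$. Along a sequence $L\to\infty$, $m^L$ converges weakly-$*$ in $L^\infty(0,\infty)$ to some $m$ with values in $\cM$. Let $Z$ solve \eqref{eq:SDE} for this $m$, with the same initial value and Brownian motion as $Z^L$. For each sample path,
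\[
 |Z^L(t)-Z(t)|\le C\int_0^t|Z^L-Z|\,\dd s+\Big|\int_0^t\nabla\big((m^L_s-m_s)\cdot\Psi\big)(Z(s))\,\dd s\Big|.
\]
The last term tends to zero for each $t$ and is uniformly Lipschitz in $t$. By Gr\"onwall's lemma, $Z^L\to Z$ locally uniformly. By dominated convergence, $x^L\to x:=\rho(\Psi)-\bb$ locally uniformly.

Since $|\Pi x^L|\le m_{\max}/L$, each $\rho_t$ is feasible, so $m\cdot x\le0$. On the other hand, $\int_0^Tm\cdot x\,\dd t=\lim\int_0^Tm^L\cdot x^L\,\dd t\ge0$. Thus $m\cdot x=0$ almost everywhere, which means $\Sigma_t:A_t=0$. The bound $\KL(\rho_t)\le H$ and \eqref{eq:decay} pass to the limit by lower semicontinuity.

\underline{Uniqueness.}
Couple two solutions through the same initial value and Brownian motion. Taylor's formula gives, on bounded time intervals,
\[
 \frac{\dd}{\dd t}\frac12\E|Z-Z'|^2\le C\,\E|Z-Z'|^2-(m-m')\cdot(x-x').
\]
By complementarity and \eqref{eq:feasible}, $(m-m')\cdot(x-x')=-m\cdot x'-m'\cdot x\ge0$. Hence $Z=Z'$.
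\end{proof}

\subsection{Long-time behavior}\label{app:bias}

\begin{proof}[Proof of Theorem~\ref{thm:bias}]
Write $\bb=\bb_{\Tw}$.

(i) Consider the smooth convex function $\ell(m)=\log\gamma(e^{-m\cdot(\Psi-\bb)})$ on $\cM$. For $m\ne0$, the function $m\cdot(\Psi-\bb)$ takes a negative value. Otherwise, since its $\mu$-integral is nonpositive, it would vanish $\mu$-almost everywhere, hence identically, contradicting Lemma~\ref{lem:nondeg}. So $\ell\to\infty$ along every ray of $\cM$, and $\ell$ has a minimizer $m_*=(p_*,\Sigma_*)$.

Set $\rho_*=\pi_{m_*}$. Since $\nabla\ell(m_*)=\bb-\rho_*(\Psi)$, the optimality conditions say that $\rho_*$ is feasible and that $m_*\cdot(\rho_*(\Psi)-\bb)=0$. Therefore, for every $\rho$,
\begin{equation}\label{eq:pythagoras}
 \KL(\rho)-\KL(\rho_*)=\KL(\rho\,|\,\rho_*)-m_*\cdot(\rho(\Psi)-\bb).
\end{equation}
If $\rho$ is feasible, the right side is at least $\KL(\rho\,|\,\rho_*)$. This is the Pythagorean inequality of \citet{csiszar1975}, and it proves (i).

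(ii) Combine \eqref{eq:pythagoras} with \eqref{eq:decay} for $\mu'=\rho_*$, and apply (S3) to $\pi_{m_*}$. The statement on $\rho^N$ then follows from Theorem~\ref{thm:hydro}(i).

(iii) The law $\rho_\circ$ exists and is unique, by (S1) and strict convexity. If it is feasible for \eqref{eq:program}, then $\rho_*=\rho_\circ$. If $\Sigma_*=0$, then \eqref{eq:pythagoras} shows that $\rho_*$ minimizes $\KL$ among all interpolating laws, so again $\rho_*=\rho_\circ$. Thus $\Sigma_*\ne0$ whenever $\rho_\circ$ is not feasible. In that case complementarity makes $2\Id-\eta K(\rho_*)$ singular.

(iv) Under (A4), analyticity makes $\Gamma(\rho)$ invertible for every $\rho$ with a density. Integration by parts gives $\rho_*(\mathcal L\Psi)=\Gamma(\rho_*)m_*$. Integrate \eqref{eq:moments} over $[t,t+1]$. Since $\rho_t\to\rho_*$ in $W_2$ and $m$ is bounded, we get $\Gamma(\rho_*)\int_t^{t+1}(m_s-m_*)\,\dd s\to0$.
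\end{proof}

\section{Proof of the hydrodynamic limit}\label{app:hydro}

\paragraph{Structure of the section.}
After setting up a coupling, we expand one step of the algorithm (Lemma~\ref{lem:step}) and deduce an energy inequality (Lemma~\ref{lem:energy}). Lemmas~\ref{lem:total} and~\ref{lem:violation} control its two error terms. A stopping-time argument then closes the estimate.

\subsection{Coupling and notation}

\paragraph{Configuration space.}
Equip $(\R^d)^N$ with $\langle v,v'\rangle=N^{-1}\sum_iv_i\cdot v_i'$ and the associated norm $\|\cdot\|$. For a function $\psi$ on $\R^d$, write
\[
 \psi[\theta]=\frac1N\sum_i\psi(\theta_i),\qquad\nabla\psi(\theta)=(\nabla\psi(\theta_i))_{i\le N}.
\]
Let $J_\theta$ be the differential of $\phi[\theta]$. Then $J_\theta^*q=\nabla(q\cdot\phi)(\theta)$ and $J_\theta J_\theta^*=\kappa[\theta]$.

If $\psi$ has bounded derivatives, then $\psi[\theta]$ and $\nabla\psi(\theta)$ are Lipschitz in $\theta$, uniformly in $N$. So is $J_\theta$ in operator norm. Moreover,
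\begin{equation}\label{eq:taylor}
 \psi[w]-\psi[z]=\langle\nabla\psi(z),w-z\rangle+O(\|w-z\|^2).
\end{equation}
Since $\max_i|(J_\theta^*q)_i|\le C|q|$, Taylor expansions in a direction $J_\theta^*q$ are valid to every order, uniformly in $N$.

\paragraph{Reference particles.}
Let $Z_1,\dots,Z_N$ be independent solutions of \eqref{eq:SDE}. Put
\[
 z^k=(Z_i(kh))_{i\le N},\qquad\xi_i^k=h^{-1/2}\big(B_i((k+1)h)-B_i(kh)\big).
\]
For i.i.d.\ initial weights, take $z^0=\theta^0$. In general, draw $z^0$ independently of $\theta^0$, and relabel the initial weights so that they are optimally matched with $z^0$. This does not change the law of $(\rho_k^N)_k$, and it gives $\|\theta^0-z^0\|\to0$ in probability. We write $\E_k$ for the conditional expectation given the past up to time $kh$. A quantity with index $k$ is \emph{predictable} if it is determined by this past.

Let $k_T=\lfloor T/h\rfloor$ and $\Theta=(\Psi,\,D\Psi D\Psi^T,\,|\cdot|^2)$. The sampling error is
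\[
 \beta_k=\max_{j\le k}\big|\Theta[z^j]-\rho_{jh}(\Theta)\big|,\qquad\text{and}\qquad\E\beta_{k_T}^2\le C/N.
\]
Indeed, by It\^o's formula, the error at time $t$ is the sum of an initial term, a time integral and a martingale. Each is an average of $N$ independent centered terms with bounded variance, by (A3), and Doob's inequality handles the supremum. It\^o's formula also shows that $A_t$ and $\Gamma_t:=\Gamma(\rho_t)$ are Lipschitz in $t$.

\paragraph{Projected iterate and energy.}
By Lemma~\ref{lem:nondeg} with $\Sigma=0$, the matrices $K(\rho_t)$, $t\le T$, form a compact set of positive definite matrices. Using a cutoff, choose a smooth matrix function $G$ with bounded derivatives such that $c\,\Id\preceq G\preceq C\,\Id$ everywhere and $G(K)=K^{-1}$ near this set. Define
\[
 u_k=G(\kappa[\theta^k])\,r_k,\qquad w^k=\theta^k-J_{\theta^k}^*u_k,\qquad e^k=w^k-z^k,
\]
\[
 \cE_k=\frac12\|e^k\|^2+\frac14\,r_k\cdot u_k.
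\]
The point $w^k$ is an approximate projection onto the interpolation manifold, in the spirit of \citet{katzenberger1991} and \citet{arora2022}. For a single mode, $\cE_k$ corresponds to the quadratic part of the self-stabilization energy of \citet{damian2023}. We have
\[
 |r_k|^2+\|\theta^k-z^k\|^2\le C\cE_k,\qquad\cE_0\le C\big(\|\theta^0-z^0\|^2+\beta_0^2\big).
\]
We also set
\begin{gather*}
 \nu=\sqrt h+N^{-1/2},\qquad\sigma_k=h+|r_k|^2,\qquad\bar m_k=(\bar p_k,\bar\Sigma_k)=\int_{kh}^{(k+1)h}m_t\,\dd t,\\
 \cD_k=r_k\cdot A_{kh}r_k\ge0,\qquad V_k=\big(\eta_{kh}\lambda_1(\kappa[\theta^k])-2\big)_+,\\
 \cR_k=|r_k|\sqrt{\cD_k}+\sigma_k\big(\sqrt{\cE_k}+\beta_k+\nu\big).
\end{gather*}
For a small $\delta>0$, to be fixed in Lemma~\ref{lem:total}, let
\[
 \tau=\min\{k:\cE_k>\delta^2\text{ or }\beta_k>\delta^2\}\wedge k_T.
\]
We assume that $\nu\le\delta^2$. For $k<\tau$, the norms $\|z^k\|$ and $\|\theta^k\|$ are bounded, and $\kappa[\theta^k]$ is within $C\delta$ of $K(\rho_{kh})$. We will also use
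\[
 h|r_k|\le\nu\sigma_k,\qquad\sigma_k^2\le C\sigma_k(\cE_k+\nu^2),\qquad\cR_k\le C\sigma_k.
\]
Constants never depend on $N$, $h$ or $k$. Until $\delta$ is fixed, they do not depend on $\delta$ either.

\subsection{One step of the algorithm}

\begin{lemma}[One-step expansion]\label{lem:step}
For $k<\tau$,
\begin{equation}\label{eq:step}
 e^{k+1}-e^k=-\nabla\big((m_k^N-\bar m_k)\cdot\Psi\big)(z^k)+R_k+M_{k+1},
 \qquad m_k^N=\Big(q_k,\ \frac{\eta_{kh}^2}4\,r_kr_k^T\Big).
\end{equation}
Here $q_k$ and $R_k$ are predictable, and
\[
 |q_k|\le C\sigma_k,\qquad\|R_k\|\le C\cR_k,\qquad\E_kM_{k+1}=0,\qquad\E_k\|M_{k+1}\|^2\le C\nu^2\sigma_k.
\]
\end{lemma}

\begin{proof}
In this proof and the next, we drop the index $k$ and use primes for step $k+1$. We write
\[
 \eta=\eta_{kh},\quad J=J_\theta,\quad K=\kappa[\theta],\quad A^N=2\Id-\eta K,\quad s=A^Nr.
\]
Since $A^N=A_{kh}+O(\sqrt\cE+\beta)$ and $0\preceq A_{kh}\preceq2\Id$,
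\begin{equation}\label{eq:s}
 |s|\le\sqrt{2\cD}+C(\sqrt\cE+\beta)|r|.
\end{equation}
Split the step as $\theta^+=\theta-\eta J^*r$ and $\theta'=\theta^++\omega$, where $\omega=-h\theta+\sqrt{2h}\,\xi$. Define $r^+,u^+,w^+$ from $\theta^+$, using the labels $y_{kh}$.

\underline{Gradient step.}
Taylor's formula gives
\begin{equation}\label{eq:rplus}
 r^+=(\Id-\eta K)r+Q(r)+O(|r|^3),\qquad\kappa[\theta^+]=K+\Lambda(r)+O(|r|^2),
\end{equation}
where $Q$ is quadratic and $\Lambda$ is linear. For small $\delta$, $G$ is the inverse at both $K$ and $\kappa[\theta^+]$. Hence $u^+=u-\eta r+O(|r|^2)$. The definition of $s$ gives $u=\frac\eta2r+\frac12K^{-1}s$, so
\[
 u^+=-\tfrac\eta2r+O(|s|+|r|^2).
\]
By definition,
\[
 w^+-w=-J^*(u^+-u+\eta r)-(J_{\theta^+}^*-J^*)u^+.
\]
The $i$-th component of $(J_{\theta^+}^*-J^*)u^+$ is
\[
 -\eta\nabla^2(u^+\cdot\phi)\,\nabla(r\cdot\phi)+O(|r|^3)
 =\frac{\eta^2}4\nabla|\nabla(r\cdot\phi)|^2+O(|r||s|+|r|^3),
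\]
evaluated at $\theta_i$. Since $|\nabla(r\cdot\phi)|^2=rr^T:\kappa$, we obtain
\begin{equation}\label{eq:wplus}
 w^+-w=-J^*(u^+-u+\eta r)-\frac{\eta^2}4\nabla(rr^T:\kappa)(\theta)+O(|r||s|+|r|^3).
\end{equation}

\underline{Noise step.}
Let $\psi$ have bounded derivatives. The increments $\psi(\theta_i')-\psi(\theta_i^+)$ are conditionally independent, with mean $O(h(1+|\theta_i|))$ and variance $O(h)$. The labels move by $O(h)$. Therefore
\begin{equation}\label{eq:noise}
 \big(r'-r^+,\ \kappa[\theta']-\kappa[\theta^+]\big)\ \text{ has conditional mean }O(h)\text{ and second moment }O(h\nu^2).
\end{equation}
The residuals are bounded and $G$ is smooth, so the same holds for $\Delta u=u'-u^+$. Write
\[
 w'-w^+=\omega-J_{\theta^+}^*\Delta u-(J_{\theta'}^*-J_{\theta^+}^*)u^+-(J_{\theta'}^*-J_{\theta^+}^*)\Delta u.
\]
The last three terms have conditional means
\[
 -J^*\E_k\Delta u+O(h|r|),\qquad O(h|r|),\qquad O(h\nu).
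\]
The third of these follows from the Cauchy--Schwarz inequality and $\E_k\|\omega\|^2\le Ch$. Their conditional second moments are $O(h\nu^2)$, $O(h|r|^2)$ and $O(h\nu^2)$.

\underline{Comparison.}
By \eqref{eq:SDE},
\[
 z'-z=-hz-\nabla(\bar m\cdot\Psi)(z)+\sqrt{2h}\,\xi+R^z,\qquad\E_k\|R^z\|^2\le Ch^3.
\]
Set $q=\E_ku'-u+\eta r$, which is $O(\sigma)$. In $e'-e$ the terms $\sqrt{2h}\,\xi$ cancel. We have $h(\theta-z)=O(\sigma\sqrt\cE)$, and evaluating $\nabla(m^N\cdot\Psi)$ at $z$ instead of $\theta$ also costs $O(\sigma\sqrt\cE)$. By \eqref{eq:s}, the remainder in \eqref{eq:wplus} is $O(\cR)$. The other conditional means are $O(\nu\sigma)$, and the centered parts have second moment $O(\nu^2\sigma)$.
\end{proof}

\begin{lemma}[Energy inequality]\label{lem:energy}
There is an adapted process $\widetilde\cE_k$, with $\frac12\cE_k\le\widetilde\cE_k\le\frac32\cE_k$ for all $k$, such that for $k<\tau$,
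\begin{equation}\label{eq:energy}
 \E_k\widetilde\cE_{k+1}-\widetilde\cE_k\le-c\,\cD_k+C\sigma_k\big(\widetilde\cE_k+\beta_k+\nu\big)+ChV_k.
\end{equation}
\end{lemma}

\begin{proof}
Call a term \emph{admissible} if it is $O(\sigma(\cE+\beta+\nu)+|r|\sqrt{\cE\cD})$. Examples are $|r|^4$, $h|r|$, $\sigma^2$ and $\cR\sqrt\cE$. By \eqref{eq:s}, so is $|r|^2|s|$. We write $\simeq$ for equality up to admissible terms.

\underline{The distance.}
By Lemma~\ref{lem:step} and \eqref{eq:taylor},
\[
 \tfrac12\E_k\|e'\|^2-\tfrac12\|e\|^2\simeq-(m^N-\bar m)\cdot\big(\Psi[w]-\Psi[z]\big).
\]
We have $\phi[w]-y_{kh}=r-Ku+O(|r|^2)=O(|r|^2)$ and $\phi[z]-y_{kh}=O(\beta)$. So the vector components contribute an admissible term. For the matrix components,
\[
 \eta\big(\kappa[w]-\kappa[z]\big)=A_{kh}-A^N+\Lambda'(r)+O(|r|^2+\beta),
\]
where $\Lambda'$ is linear. Hence
\begin{equation}\label{eq:distance}
 \tfrac12\E_k\|e'\|^2-\tfrac12\|e\|^2\simeq-\frac\eta4\cD+\frac\eta4\,r\cdot s-\frac\eta4\,r\cdot\Lambda'(r)r+\frac1\eta\,\bar\Sigma:(A_{kh}-A^N).
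\end{equation}
By complementarity, $\bar\Sigma:A_{kh}=\int_{kh}^{(k+1)h}\Sigma_t:(A_{kh}-A_t)\,\dd t=O(h^2)$. Since $\bar\Sigma\succeq0$ and $-A^N\preceq V\,\Id$, we also have $-\bar\Sigma:A^N\le ChV$.

\underline{The oscillation.}
We have $(\Id-\eta K)K^{-1}(\Id-\eta K)=K^{-1}-\eta A^N$. So \eqref{eq:rplus} gives
\[
 r^+\cdot u^+-r\cdot u=-\eta\,r\cdot s+(\text{a cubic form in }r)+O(|r|^4).
\]
The map $(K,r)\mapsto r\cdot G(K)r$ has gradient $O(|r|)$ and bounded second derivatives. By \eqref{eq:noise}, $\E_k[r'\cdot u']\simeq r^+\cdot u^+$. After multiplication by $\frac14$, the term $r\cdot s$ cancels the one in \eqref{eq:distance}. Therefore
\begin{equation}\label{eq:cubic}
 \E_k\cE'-\cE\le-\frac\eta4\cD+\mathcal C(\theta,\eta;r)+ChV+\text{admissible terms},
\end{equation}
where $\mathcal C$ is a cubic form in $r$. Its coefficients are polynomials in $\eta$, in the entries of $G(\kappa[\theta])$, and in finitely many averages $\psi[\theta]$ of bounded smooth functions. They are thus defined for all $\theta$, bounded, and Lipschitz in $(\theta,\eta)$, uniformly in $N$.

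\underline{Removing the cubic term.}
This term is not admissible, but it changes sign at each step. Let $\chi$ be an even smooth cutoff, equal to one near zero. Set
\[
 f(\theta,\eta;r)=\tfrac12\chi(r)\,\mathcal C(\theta,\eta;r),\qquad\widetilde\cE_k=\cE_k+f(\theta^k,\eta_{kh};r_k).
\]
We take the support of $\chi$ small enough that $|f|\le\frac12\cE$, and then $\delta$ small enough that $\chi(r_k)=1$ for $k<\tau$. Since $f$ is odd in $r$,
\[
 |f(\theta',\eta';r')+f(\theta,\eta;r)|\le C|r|^2|r'+r|+C|r'+r|^3+C|r|^3\big(\|\theta'-\theta\|+h\big).
\]
Now $|r'+r|\le|s|+C(|r|^2+\|\omega\|+h)$, $\|\theta'-\theta\|\le C|r|+\|\omega\|$ and $\E_k\|\omega\|^3\le Ch^{3/2}$. The conditional expectation of the right side is therefore
\[
 O\big(|r|^2|s|+|r|^4+\sqrt h\,\sigma\big),
\]
which is admissible. Thus $\E_kf'-f\simeq-2f=-\mathcal C$, and this cancels the cubic term in \eqref{eq:cubic}. Finally, $C|r|\sqrt{\cE\cD}\le\frac\eta8\cD+C'\sigma\cE$.
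\end{proof}

\subsection{The total size of the oscillations}

\begin{lemma}[Total oscillation]\label{lem:total}
Let $Y_k=N^{-1}\sum_iD\Psi(z_i^k)\,e_i^k$. For $k<\tau$,
\begin{equation}\label{eq:Y}
 Y_{k+1}-Y_k=-\Gamma_{kh}(m_k^N-\bar m_k)+R_k'+M_{k+1}',
\end{equation}
where $|R_k'|\le C\cR_k$, $\E_kM'_{k+1}=0$ and $\E_k|M'_{k+1}|^2\le C\sigma_k(\cE_k+\nu^2)$. Moreover, $\delta$ can be fixed, independently of $N$ and $h$, so that
\[
 S:=\E\sum_{k<\tau}\sigma_k\le C.
\]
\end{lemma}

\begin{proof}
Put $X_i=D\Psi(z_i^{k+1})-D\Psi(z_i^k)$ and $\Delta e=e^{k+1}-e^k$. Then $Y_{k+1}-Y_k$ is the average over $i$ of
\[
 D\Psi(z_i^k)\Delta e_i+X_ie_i^k+X_i\Delta e_i.
\]
By \eqref{eq:step} and the definition of $\beta_k$, the first average has conditional mean $-\Gamma_{kh}(m_k^N-\bar m_k)+O(\cR_k)$. The $X_i$ are bounded, with $|\E_kX_i|\le Ch(1+|z_i^k|)$ and $N^{-1}\sum_i\E_k|X_i|^2\le Ch$. Also $\E_k\|\Delta e\|^2\le C(\sigma_k^2+\nu^2\sigma_k)$. So the other two averages have conditional means $O(h\sqrt{\cE_k})$ and $O(\nu\sigma_k)$. All three have second moments $O(\sigma_k(\cE_k+\nu^2))$. This proves \eqref{eq:Y}.

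The number $S$ is finite because the residuals are bounded. Summing \eqref{eq:energy} and using $V_k\le C$ gives, for every $j$,
\begin{equation}\label{eq:crude}
 \E\big[\mathbf 1_{\tau>0}\,\cE_{j\wedge\tau}\big]+\E\sum_{k<\tau}\cD_k\le C(1+\delta^2S).
\end{equation}
Since $|Y_k|\le C\sqrt{\cE_k}$, it follows with the Cauchy--Schwarz inequality that
\begin{equation}\label{eq:crude2}
 \E\big[\mathbf 1_{\tau>0}|Y_{j\wedge\tau}|\big]\le C(1+\delta\sqrt S),\qquad
 \E\sum_{k<\tau}\cR_k\le C(\sqrt S+\delta S).
\end{equation}

Split $[0,T]$ into $\lceil T/\delta\rceil$ intervals $I$ of length at most $\delta$, and pick $t_I\in I$. Define the deterministic vectors
\[
 \mathsf m_I=(\mathsf p_I,\mathsf S_I)=\E\sum_{k<\tau,\ kh\in I}m_k^N\ \in\cM.
\]
Sum \eqref{eq:Y} over each interval and take expectations. Replacing $\Gamma_{kh}$ by $\Gamma_{t_I}$ costs $C\delta\sigma_k$ per step. By \eqref{eq:crude2},
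\[
 \sum_I|\Gamma_{t_I}\mathsf m_I|\le C\big(\delta^{-1}+\sqrt S+\delta S\big).
\]
In the same way, \eqref{eq:crude} gives
\[
 \sum_I\mathsf S_I:A_{t_I}\le C\,\E\sum_{k<\tau}\cD_k+C\delta S\le C(1+\delta S).
\]
For $m\in\cM$ we have $m\cdot(\rho_t(\Psi)-\bb_t)=-\Sigma:A_t/\eta_t$. Lemma~\ref{lem:nondeg} and Young's inequality therefore give $|m|\le C(|\Gamma_tm|+\Sigma:A_t)$. Applying this to each $\mathsf m_I$,
\[
 S\le T+C\sum_I\tr\mathsf S_I\le C\big(\delta^{-1}+\sqrt S+\delta S\big).
\]
The last constant does not depend on $\delta$. We fix $\delta$ so that $C\delta\le\frac12$, and $S$ is then bounded.
\end{proof}

\subsection{The sharpness does not stay above the threshold}

Set $\eps=(h\log(N/h))^{1/4}$, which tends to zero by assumption.

\begin{lemma}[Excess sharpness]\label{lem:violation}
We have $\E\sum_{k<\tau}hV_k\le C\eps$.
\end{lemma}

\begin{proof}
Let $\ell=\lceil C_1\eps^{-1}\log(N/h)\rceil$, so that $h\ell=O(\eps^3)$. Divide time into blocks $\{j,\dots,j+\ell\}$ with $j\in\ell\mathbb N$. Call a block \emph{calm} if
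\[
 |r_j|\le c_1\eps\qquad\text{and}\qquad\max_{j\le k\le j+\ell}\|\theta^k-\theta^j\|\le c_1\eps.
\]
The constants $c_1\le1$ and $C_1$ are chosen below.

\underline{A calm block is unlikely to start above the threshold.}
We claim that
\begin{equation}\label{eq:calm}
 \Prob(\text{the block is calm and }V_j\ge\eps)\le h.
\end{equation}
The proof adapts the two-trajectory argument that \citet{jin2017} use for saddle points.

Condition on the past at step $j$, and assume $|r_j|\le c_1\eps$ and $V_j\ge\eps$. Let $U=\Id-\eta_{jh}J_{\theta^j}^*J_{\theta^j}$ and $\eps'=\eps/(4n+4)$. The deterministic part of step $k$ has Jacobian
\[
 (1-h)\Id-\eta_{kh}J_\theta^*J_\theta-\eta_{kh}\operatorname{diag}\big(\nabla^2(r\cdot\phi)(\theta_i)\big),\qquad r=\phi[\theta]-y_{kh}.
\]
For $k$ in the block and $\|\theta-\theta^j\|\le c_1\eps$, it differs from $U$ by at most $C(c_1\eps+h\ell)$ in operator norm. We fix $c_1$ so that this is eventually at most $\eps'$.

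The symmetric operator $U$ has at most $n$ eigenvalues of modulus greater than one. One of them has modulus $1+V_j\ge1+\eps$. Let $v$ be a corresponding unit eigenvector. Some open interval $(\varrho_-,\varrho_+)\subset(1,1+\eps)$ of length $4\eps'$ contains no modulus of an eigenvalue. Let $P$ be the spectral projection onto the moduli at least $\varrho_+$, so that $Pv=v$. If $\|P^\perp x\|\le\|Px\|$ and $\|x'-Ux\|\le\eps'\|x\|$, then
\[
 \|Px'\|\ge(\varrho_+-2\eps')\|Px\|,\qquad\|P^\perp x'\|\le(\varrho_-+2\eps')\|Px\|.
\]
So the cone $\{\|P^\perp x\|\le\|Px\|\}$ is preserved, and $\|Px\|$ grows by a factor of at least $1+2\eps'$.

The variable $\zeta=\langle\xi^j,v\rangle$ is Gaussian with variance $1/N$. It is independent of the component of $\xi^j$ orthogonal to $v$ and of all later noise. Condition on these as well. Two values $\zeta_1,\zeta_2$ produce trajectories that differ by $\sqrt{2h}(\zeta_1-\zeta_2)v$ at step $j+1$. If both are calm, the cone estimate applies to their difference at each later step of the block, and
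\[
 \sqrt{2h}\,|\zeta_1-\zeta_2|\,(1+2\eps')^{\ell-1}\le2c_1\eps.
\]
This bounds the diameter of the set of calm values of $\zeta$. Its probability is thus at most $C\sqrt{N/h}\,(1+2\eps')^{1-\ell}$. For $C_1$ large, depending only on $n$, this is at most $h$.

\underline{Few blocks fail to be calm.}
Suppose $j+\ell<\tau$, and put $\mathsf s_j=\sum_{k=j}^{j+\ell}\sigma_k\mathbf 1_{k<\tau}$. Using $\theta^k=z^k+e^k+O(|r_k|)$ and \eqref{eq:step},
\[
 |r_j|+\max_k\|\theta^k-\theta^j\|\le C(\sqrt{\mathsf s_j}+\mathsf s_j)+\max_k\Big\|\sum_{l=j}^{k-1}M_{l+1}\mathbf 1_{l<\tau}\Big\|+\max_k\|z^k-z^j\|,
\]
where the maxima are over the block. By Doob's inequality, the last two terms have second moments at most $C\,\E\mathsf s_j$ and $Ch\ell$. Markov's inequality gives
\[
 \Prob(j+\ell<\tau\text{ and the block is not calm})\le C\eps^{-2}\big(\E\mathsf s_j+h\ell\big).
\]
By Lemma~\ref{lem:total}, the expected number of such blocks is at most $C\eps^{-2}$. At most one further block satisfies $j<\tau\le j+\ell$.

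\underline{Conclusion.}
On a calm block with $V_j<\eps$, we have $V_k\le C\eps$ throughout. On the other blocks we use $V_k\le C$. With \eqref{eq:calm},
\[
 \E\sum_{k<\tau}hV_k\le C\eps+Ch+Ch\ell\,(1+\eps^{-2})\le C\eps.\qedhere
\]
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:hydro}]
Let $C$ be the constant in \eqref{eq:energy}, and set $g_k=\exp(-C\sum_{j<k}\sigma_j)$. Then $g_{k+1}$ is known at step $k$, and $g_{k+1}(1+C\sigma_k)\le g_k$. In particular $\sum_kC\sigma_kg_{k+1}\le1$. By Lemma~\ref{lem:energy}, the nonnegative process
\[
 X_k=\mathbf 1_{\tau>0}\Big(g_{k\wedge\tau}\widetilde\cE_{k\wedge\tau}+c\sum_{j<k\wedge\tau}g_{j+1}\cD_j\Big)
\]
satisfies
\[
 \E_kX_{k+1}\le X_k+\mathbf 1_{k<\tau}\big(C\sigma_kg_{k+1}(\beta_k+\nu)+ChV_k\big).
\]
The sum of these error terms is at most $\beta_{k_T}+\nu+C\sum_{k<\tau}hV_k$. By Lemma~\ref{lem:violation}, its expectation is $O(\eps+N^{-1/2})$. Optional stopping at the first time $X_k>x$ gives
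\[
 \Prob\big(\max_kX_k>x\big)\le\frac{C\Delta}x,\qquad\Delta:=\E[\cE_0\wedge\delta^2]+\eps+N^{-1/2}\to0.
\]
By Lemma~\ref{lem:total}, $\sum_{k<\tau}\sigma_k$ and $1/g_\tau$ are bounded in probability. Also $\Prob(\tau=0)\to0$. Therefore
\begin{equation}\label{eq:final}
 \max_{k\le\tau}\cE_k+\sum_{k<\tau}\cD_k=O_{\Prob}(\Delta).
\end{equation}
Since $\beta_{k_T}\to0$ in probability, it follows that $\Prob(\tau=k_T)\to1$.

(i) We have $\|\theta^k-z^k\|^2\le C\cE_k$. For i.i.d.\ initial weights, $\E\cE_0\le C/N$, which gives the stated rate. The empirical law of the independent paths $Z_i$ converges in $W_2$ on $C([0,T];\R^d)$, and $t\mapsto\rho_t$ is continuous in $W_2$. The uniform convergence follows.

(ii) The operator $N\nabla^2E$ equals $J_\theta^*J_\theta+O(|r_k|)$ in operator norm. The nonzero eigenvalues of $J_\theta^*J_\theta$ are those of $\kappa[\theta^k]$, and $\kappa[\theta^k]-K(\rho_{kh})\to0$ uniformly in $k$.

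(iii) By \eqref{eq:s}, \eqref{eq:rplus} and \eqref{eq:noise},
\[
 \E_k|r_{k+1}+r_k|^2\le C\big(\cD_k+\sigma_k(\cE_k+\beta_k+\nu)\big)\qquad(k<\tau).
\]
By \eqref{eq:final}, the sum of the right sides tends to zero in probability. Stop when this predictable sum would exceed a small level, and apply Markov's inequality. This gives the first claim.

Next, \eqref{eq:final} shows that $\max_{k\le\tau}|Y_k|$, $\sum_{k<\tau}\cR_k$ and $\sum_{k<\tau}\E_k|M'_{k+1}|^2$ tend to zero in probability. The same stopping argument, with Doob's inequality, controls the martingale in \eqref{eq:Y}. Hence
\[
 \max_{k\le\tau}\Big|\sum_{j<k}\Gamma_{jh}(m_j^N-\bar m_j)\Big|\to0\qquad\text{in probability}.
\]
Under (A4), $\Gamma_t$ is invertible, and its inverse is Lipschitz on $[0,T]$. Summation by parts removes the factor $\Gamma_{jh}$. The matrix component of the resulting limit is the second claim.
\end{proof}

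\section{Examples}

\subsection{The assumptions for a tanh network}\label{app:example}

\begin{proof}[Proof of Proposition~\ref{prop:example}]
The function $\phi$ is analytic, and it is bounded together with all its derivatives. Order the inputs along a direction that separates them. For $1\le j\le n$, let $\varsigma^j\in\{\pm1\}^n$ equal $+1$ at the indices $a\ge j$ and $-1$ elsewhere. Each vector $\pm\mathsf R\varsigma^j$ is the limit of $\phi$ along a ray on which $D\phi\to0$. Every $y\in\R^n$ can be written as
\[
 y=\frac{y_1+y_n}2\,\varsigma^1+\sum_{j=2}^n\frac{y_j-y_{j-1}}2\,\varsigma^j,
\]
and the absolute values of these coefficients sum to at most $n\max_a|y_a|$.

If $p\cdot\phi$ is constant, the constant is $p\cdot\phi(0)=0$. Then $p\cdot\varsigma^j=0$ for all $j$, so $p=0$. This proves (A1).

The set $\{\Phi(\mu):\KL(\mu)<\infty,\ \eta K(\mu)\prec2\Id\}$ is convex. Narrow Gaussians far along the rays show that its closure contains all the $\pm\mathsf R\varsigma^j$, and hence the cube $[-\mathsf R/n,\mathsf R/n]^n$. A convex set contains the interior of its closure. This proves (A2).

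For (A4), suppose that $p\cdot\phi+\Sigma:\kappa$ is constant, with $\Sigma$ symmetric. The constant is zero, since $\Psi(0)=0$. Setting $\mathsf a=0$ gives
\[
 \sum_{a,a'}\Sigma_{aa'}\tanh(\mathsf w\cdot\hat x_a)\tanh(\mathsf w\cdot\hat x_{a'})=0\qquad\text{for all }\mathsf w.
\]
If $n=1$, this gives $\Sigma=0$. Otherwise fix $a\ne a'$. As no three inputs are collinear, some $\mathsf w^0$ is orthogonal to $\hat x_a$ and $\hat x_{a'}$ and to no other input. Replace $\mathsf w$ by $\mathsf w+t\mathsf w^0$ and let $t\to\infty$. We obtain a polynomial in $X=\tanh(\mathsf w\cdot\hat x_a)$ and $X'=\tanh(\mathsf w\cdot\hat x_{a'})$ that vanishes on $(-1,1)^2$. Its quadratic part is $\Sigma_{aa}X^2+2\Sigma_{aa'}XX'+\Sigma_{a'a'}X'^2$. Hence $\Sigma=0$, and then $p=0$.
\end{proof}

\subsection{Delayed instability at exponential width}\label{app:delay}

\begin{proof}[Proof of Proposition~\ref{prop:delay}]
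Such a $\rho_0$ exists because $\kappa(0)=0$. Since $\phi$ is odd in $\mathsf a$, every centered isotropic Gaussian law has $\Phi=0$. In particular the schedule is constant.

Let $\rho_t^{\rm OU}$ be the law of the Ornstein--Uhlenbeck process started from $\rho_0$. It converges to $\gamma$. For small $\epsilon>0$, there is thus a first time $t_\epsilon>0$ at which $\eta\lambda_1(K(\rho_t^{\rm OU}))=2+\epsilon$, and $t_\epsilon$ stays bounded as $\epsilon\to0$. Choose $0<b<\liminf h\log N$, and fix $\epsilon$ with $9\epsilon t_\epsilon<b$.

Define $z^0=\theta^0$ and $z^{k+1}=(1-h)z^k+\sqrt{2h}\,\xi^k$. These are independent centered Gaussian particles, whose law converges to $\rho_{kh}^{\rm OU}$ uniformly for $kh\le t_\epsilon$. By Chebyshev's inequality and a union bound,
\[
 |\phi[z^k]|\le N^{-1/3}\qquad\text{and}\qquad\eta\,\kappa[z^k]\preceq(2+2\epsilon)\Id\qquad\text{for all }k\le t_\epsilon/h,
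\]
except on an event of probability $O(h^{-1}N^{-1/3})$. This tends to zero, since $N\ge e^{b/h}$ eventually.

Outside that event, consider the map $\theta\mapsto(1-h)\theta-\eta J_\theta^*\phi[\theta]$. By the Jacobian formula in the proof of Lemma~\ref{lem:violation}, it is $(1+3\epsilon)$-Lipschitz on a ball of fixed radius $c\epsilon$ around $z^k$. As long as $\theta^k$ lies in that ball,
\[
 \|\theta^{k+1}-z^{k+1}\|\le(1+3\epsilon)\|\theta^k-z^k\|+CN^{-1/3}.
\]
By induction, for all $k\le t_\epsilon/h$,
\[
 \|\theta^k-z^k\|\le C\epsilon^{-1}\exp\Big(\frac{3\epsilon t_\epsilon-b/3}h\Big)\longrightarrow0,
\]
and the ball is never left. Hence $\rho^N_{\lfloor t_\epsilon/h\rfloor}\to\rho_{t_\epsilon}^{\rm OU}$ in probability, and this law has $\eta\lambda_1(K)=2+\epsilon$.
\end{proof}

\end{document}
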